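# The kernel of the signature on finitely generated fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely generated field of transcendence degree $n$ over $\mathbb Q$ has $u$-invariant $2^{n+2}$ in the sense of Elman and Lam. That is, $2^{n+2}$ is the largest dimension of an anisotropic quadratic form whose signature vanishes on the real spectrum. The field may be real, and its constant field may have real places. The proof constructs a coherent lattice whose sections satisfy the hypotheses of the circle method and inherit, approximately, the vanishing of the signature.

## 1. Introduction

Over several classes of ground fields, a quadratic form on a function field in $n$ variables is known to be isotropic once its dimension is large:

- (U1) over an algebraically closed field, or a finite field, dimension greater than $2^n$, respectively $2^{n+1}$, suffices, by Tsen–Lang theory;
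- (U2) over a $p$-adic field, dimension greater than $2^{n+2}$ suffices, by Leep [Le], building on Heath-Brown [HB];
- (U3) over $\mathbb R$, dimension greater than $2^n$ suffices if the function field has no ordering, by Beraldo [Ber].

Orderings give an obstruction, which is measured by the signature
$$\operatorname{Sign}:\mathrm W(F)\to C(\operatorname{Sper}F,\mathbb Z).$$
Jin and Xie [JX] use this map to compare the Gersten–Witt complex of a scheme with a Gersten complex on its real scheme. By Pfister's local-global principle, its kernel is the torsion subgroup of $\mathrm W(F)$. The *$u$-invariant* $u(F)$ of Elman and Lam [EL] is the supremum of the dimensions of the anisotropic forms in this kernel. If $F$ has no ordering, every form is torsion, and this is the classical $u$-invariant. We consider the following question:

> On an arithmetic scheme, how large can an anisotropic form be if the real scheme does not see it?

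For number fields the answer is $4$, by Hasse–Minkowski. For curves over totally imaginary number fields, Lieblich, Parimala and Suresh [LPS] deduced finiteness from a conjecture of Colliot-Thélène, and Suresh has announced the value $8$. We know of no published proof of finiteness in two or more variables. We prove that
$$u(F)=2^{n+2}$$
for every finitely generated field $F$ of transcendence degree $n$ over $\mathbb Q$. For example, $u(\mathbb Q(x_1,\dots,x_n))=2^{n+2}$.

As in Leep's work, we turn one form over $F$ into a system of $r$ quadrics in more than $4r$ variables over the constant field, and we solve the system in an extension of odd degree. For smooth complete intersections, the circle method was made to work with $9r$ variables by Rydin Myerson [RM], and with $4r+1$ variables by Kim and Yeon [KY]. Our systems are very singular. We replace smoothness by a stability condition, and we use the decoupling theorem of Guo, Oh, Zhang and Zorin-Kranich [GOZZ]. At the finite places we adapt Heath-Brown's minimization and point count.

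The main difficulty lies at the real places. One can stabilize a system by passing to a linear subspace, but this may make one of its real members definite. We therefore stabilize by passing to a *coherent subsheaf* on a model of $F$, in the spirit of Gieseker's and Simpson's comparisons between the stability of a sheaf and that of its sections. We then show that every real member of the resulting system has signature small compared with its rank. A degree argument, related to Agrachev's study of quadratic maps through their indices [Ag], gives a smooth real zero.

## 2. Conventions and preliminaries

### 2.1. On quadratic forms

**2.1.1.** We use Pfister's local-global principle and the two theorems of Springer, on extensions of odd degree and on discretely valued fields; see [Lam]. For a real symmetric form, possibly degenerate, we write $i^\pm$ for its indices of inertia. Thus $\operatorname{rk}=i^++i^-$ and $\operatorname{sign}=i^+-i^-$.

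### 2.2. On stable systems

**2.2.1.** A *filtration* on a finite-dimensional vector space $U$ is an exhaustive increasing filtration $0=U_{-1}\subset U_0\subset U_1\subset\cdots$. Its *degree* is
$$\deg U=\sum_i i\dim U_i/U_{i-1}\ge0 .$$
Subquotients carry the induced filtrations, and the degree is additive in short exact sequences. If $U\to U'$ is a filtered surjection, then $\deg U'\le\deg U$. Filtrations are *compatible* with a bilinear map $B:U\times U'\to T$ if $B(U_i,U'_j)\subset T_{i+j}$.

**2.2.2.** A *system* over a number field $k$ is a symmetric bilinear map $B:V\times V\to T$ of nonzero finite-dimensional spaces. We write $d=\dim V$, $r=\dim T$, $Q(x)=B(x,x)$, and $B_\alpha=\alpha\circ B$ for $\alpha\in T^*$. We denote by $B(K,H)$ the span of the values on $K\times H$. A zero $x$ of $Q$ is *smooth* if $B(x,V)=T$.

**Definition 2.2.3.** Let $c>0$ be rational. A system is **$c$-stable** if, after every base change $k\to\mathbb C$, all compatible filtrations satisfy
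$$c\deg T\le2\deg V .$$
It is **$\epsilon$-balanced** if, after every base change $k\to\mathbb R$, we have $|\operatorname{sign}B_\alpha|\le\epsilon\operatorname{rk}B_\alpha$ for all $\alpha$.

Both properties persist under finite extensions of $k$.

**2.2.4.** For complex subspaces $K\subset H\subset V$, a $c$-stable system satisfies
$$c\operatorname{codim}B(K,H)\le\operatorname{codim}K+\operatorname{codim}H.\tag{2.1}$$
To see this, take the filtrations $K\subset H\subset V$ and $B(K,H)=B(K,H)\subset T$ in degrees $0,1,2$. In particular $B(V,V)=T$.

Inequality (2.1) passes to a direct sum $(V_1\oplus V_2,T_1\oplus T_2)$ of systems. Indeed, let $K_1,H_1$ be the intersections with $V_1$, and let $K_2,H_2$ be the projections to $V_2$. Let $W\subset T_1^*\oplus T_2^*$ be the annihilator of $B(K,H)$. Its projection to $T_1^*$ annihilates $B(K_1,H_1)$, and $W\cap T_2^*$ annihilates $B(K_2,H_2)$. Now add the two inequalities.

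**Lemma 2.2.5.** *Let a $c$-stable system be given in coordinates, and let $E\supset k$ be a $p$-adic field with normalized valuation $v$. Consider the pairs $g\in GL_d(E)$, $h\in GL_r(E)$ such that $g$ and $h\cdot(Q\circ g)$ have integral coefficients. On this set, the function*
$$\Phi(g,h)=-\tfrac c2\,v(\det h)-v(\det g)$$
*is bounded above.*

*Proof.* Write $c/2=a/b$ with positive integers $a,b$. The points
$$(g,\ h\cdot(Q\circ g),\ z),\qquad z=(\det g)^{-b}(\det h)^{-a},$$
form an orbit of $GL_d\times GL_r$ in an affine space.

Suppose that its closure meets $\{z=0\}$. By the Hilbert–Mumford criterion for closed invariant subsets [Ke, Theorem 1.4], some cocharacter has its limit there. After diagonalization it is $g=\operatorname{diag}(t^{a_i})$, $h=\operatorname{diag}(t^{-b_l})$. Existence of the limit means that $a_i\ge0$, and that $x_ix_j$ does not occur in $Q_l$ when $a_i+a_j<b_l$. The weights $a_i$ and $\max(b_l,0)$ therefore define compatible filtrations. Since $z\to0$, we have $a\sum b_l>b\sum a_i$, which contradicts stability.

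Hence $z^{-1}$ is a polynomial in the coordinates on the orbit. It is therefore bounded at the points where all coordinates, including $z$, are integral. Where $z$ is not integral, $z^{-1}$ is bounded trivially. ∎

## 3. Main results of the paper

In Section 4 we prove the following existence theorem.

**Theorem 3.0.1.** *Let $c>4$. A $c$-stable and $(1-4/c)$-balanced system over a number field has a nonzero zero over an extension of odd degree.*

Let $F$ be finitely generated of transcendence degree $n$ over $\mathbb Q$, let $k$ be the algebraic closure of $\mathbb Q$ in $F$, and let $\varphi$ be a form of dimension $N$ over $F$. A coherent subsheaf $\mathcal E\subset F^N$ on a projective model $X$ has a sheaf of values $\mathcal T=B(\mathcal E,\mathcal E)\subset F$, where $B$ is the bilinear form of $\varphi$. Twisting by a very ample line bundle gives systems
$$H^0(X,\mathcal E(D))\times H^0(X,\mathcal E(D))\to H^0(X,\mathcal T(2D)).\tag{3.1}$$
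Sections 5 and 6 establish the two parts of the next result (cf. Propositions 5.2.3, 5.3.2 and 6.2.2).

**Theorem 3.0.2.** *Let $0<c<N/2^n$ be rational. There exist $X$ and $\mathcal E$ with the following properties.*

1. *The system (3.1) is $c$-stable for all large $D$.*
2. *If $\varphi$ is torsion and $\epsilon>0$, the system (3.1) is $\epsilon$-balanced for all large $D$.*

In Section 7 we deduce the main theorem.

**Theorem 3.0.3.** *Every finitely generated field $F$ of transcendence degree $n$ over $\mathbb Q$ satisfies $u(F)=2^{n+2}$.*

## 4. Zeros of stable systems

### 4.1. The circle method

**4.1.1.** Put $e(t)=e^{2\pi it}$. We use the following estimate [GOZZ, Theorem 1.1 and Corollary 2.1]. Let $Q$ be an $r$-tuple of integral quadratic forms in $d$ variables, and let $p\ge2$. Then
$$\Big\|\sum_{x\in\mathbb Z^d\cap[0,P]^d}e(\alpha\cdot Q(x)+\beta\cdot x)\Big\|_{L^p([0,1]^{r+d})}\ll P^{\Gamma+d/p+\epsilon},$$
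$$\Gamma=\max\Big(d'\big(1-\tfrac2p\big)-\nu\big(\tfrac12-\tfrac1p\big)-\tfrac{2(r-r')}p\Big).$$
The maximum is over the triples $(d',r',\nu)$ with the following property: for some real subspace $H$ of dimension $d'$, the forms $\alpha\cdot Q|_H$, with $\alpha$ in some space of dimension $r'$, depend on the same $\nu$ linear coordinates of $H$.

**Proposition 4.1.2.** *Suppose that a system over $\mathbb Q$ satisfies (2.1) with $c>4$, and has smooth zeros over $\mathbb R$ and over every $\mathbb Q_p$. Then it has a nonzero rational zero.*

*Proof.* Take $Q$ integral. Let $\omega\ge0$ be a smooth function which is positive at a smooth real zero, and whose compact support lies in the open set where $Q$ is a submersion. Put
$$S(\alpha,\beta)=\sum_{x\in\mathbb Z^d}\omega(x/P)\,e(\alpha\cdot Q(x)+\beta\cdot x),\qquad S(\alpha)=S(\alpha,0).$$
It suffices to show that $\int_{[0,1]^r}S(\alpha)\,d\alpha>0$ for large $P$.

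*Step 1: a moment of order less than one.* Put $\theta=4/c<1$ and $p=2+\theta$. Given a triple as in 4.1.1, let $K\subset H$ be the common kernel of the $\nu$ coordinates. Then (2.1) gives $2(d-d')+\nu\ge cr'$. It follows that $\Gamma=d(1-2/p)-2r/p$.

Fourier inversion writes $\omega(x/P)$ as an absolutely convergent integral of linear phases. Translating the box only shifts $\beta$. Hence
$$\iint|S(\alpha,\beta)|^p\,d\beta\,d\alpha\ll P^{(p-1)d-2r+\epsilon}.\tag{4.1}$$

Let $A_\alpha$ be the Hessian matrix of $\alpha\cdot Q$, and let $\|\cdot\|$ be the distance to $\mathbb Z^d$. For a small constant $\eta>0$, put
$$M(\alpha)=\#\{h\in\mathbb Z^d:|h|\le\eta P,\ \|A_\alpha h\|\le\eta/P\}.$$
The Fourier coefficients $c_h$ of $\beta\mapsto|S(\alpha,\beta)|^2$ satisfy
$$|c_h|=\Big|\sum_x\omega(x/P)\,\omega((x+h)/P)\,e(x\cdot A_\alpha h)\Big| .$$
They vanish unless $|h|\ll P$, and Poisson summation gives $|c_h|\ll P^d(1+P\|A_\alpha h\|)^{-d-1}$. By taking differences, a box with sides $\eta P$ and $\eta/P$ in $\mathbb R^d\times(\mathbb R/\mathbb Z)^d$ contains at most $M(\alpha)$ of the points $(h,A_\alpha h)$. Summing over boxes gives
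$$\sup_\beta|S(\alpha,\beta)|^2\ll P^dM(\alpha).$$
For the $h$ counted by $M(\alpha)$ we have $|c_h|\gg P^d$. Thus $\int|S|^4d\beta\gg P^{2d}M(\alpha)$. Dividing by $\sup_\beta|S|^{4-p}$, we obtain
$$\int|S(\alpha,\beta)|^pd\beta\gg P^d\,(P^dM(\alpha))^{\theta/2}\gg P^d|S(\alpha)|^\theta .$$
With (4.1), this gives
$$\int_{[0,1]^r}|P^{-d}S(\alpha)|^\theta\,d\alpha\ll P^{-2r+\epsilon}.\tag{4.2}$$

*Step 2: minor arcs.* Let $\mathfrak M(R)$ be the set of $\alpha=a/q+\gamma/P^2$ with $q\le R$, $\gcd(a,q)=1$ and $|\gamma|\le R$. Suppose that $|S(\alpha)|\ge P^{d-\delta'}$.

Split the sum along the lines in a direction $v=e_i$ or $v=e_i+e_j$. Partial summation and Weyl's lemma for a quadratic polynomial in one variable give an integer $1\le q_v\ll P^{O(\delta')}$ with $\|q_v\,\alpha\cdot Q(v)\|\ll P^{-2+O(\delta')}$. The vectors $Q(v)$ span $\mathbb Q^r$, so $\alpha\in\mathfrak M(P^{O(\delta')})$.

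Thus for each $\delta>0$ there is a $\delta'>0$ such that $|S(\alpha)|\ll P^{d-\delta'}$ outside $\mathfrak M(P^\delta)$. Since $\theta<1$, (4.2) shows that these $\alpha$ contribute $o(P^{d-2r})$.

*Step 3: major arcs.* Put
$$G(a/q)=q^{-d}\sum_{x\bmod q}e(a\cdot Q(x)/q),\qquad I(\gamma)=\int\omega(x)\,e(\gamma\cdot Q(x))\,dx .$$
On $\mathfrak M(R)$, Riemann summation gives $P^{-d}S(\alpha)=G(a/q)I(\gamma)+O(R^2/P)$. Insert this in (4.2), with $P$ a large fixed power of $R$. Since $G(0)=1$ and $I(0)>0$, we obtain
$$\sum_{q\le R}\sum_a|G(a/q)|^\theta\ll R^\epsilon,\qquad\int_{|\gamma|\le R}|I(\gamma)|^\theta d\gamma\ll R^\epsilon .$$
The forms are linearly independent, so $G(a/q)\ll q^{-1/2}$ and $I(\gamma)\ll|\gamma|^{-1/2}$. Summing over dyadic ranges, we see that $\mathfrak S=\sum G(a/q)$ and $\mathfrak J=\int I(\gamma)d\gamma$ converge absolutely.

The series $\mathfrak S$ is the absolutely convergent product of the $p$-adic densities, which are positive by Hensel's lemma. The integral $\mathfrak J$ is the density at $0$ of $Q_*(\omega\,dx)$, which is positive. For small $\delta$, the major arcs therefore contribute $(\mathfrak S\mathfrak J+o(1))P^{d-2r}$. ∎

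### 4.2. Finite places

**Lemma 4.2.1.** *Let $Q$ be an $r$-tuple of quadratic forms on $\mathbb F_q^d$, in any characteristic. For a subspace $K$, put $w(K)=\dim\{\alpha:\alpha\cdot Q|_K=0\}$. Suppose that $\operatorname{codim}K\ge\kappa\,w(K)$ for all $K$, where $\kappa>2$.*

*Then the zero set $Z$ has $q^{d-r}(1+O(q^{-\eta}))$ elements, of which $O(q^{d-r-\eta})$ are not smooth. Here $\eta>0$ and the constants depend only on $d$, $r$ and $\kappa$.*

*Proof.* The sets of parameters below belong to finitely many constructible families over $\mathbb Z$. Thus one of dimension at most $w$ has $O(q^w)$ points.

Let $K$ have codimension $j$. Let $R_\alpha$ be the radical of the polar form of $\alpha\cdot Q|_K$, and put $\rho=\dim K/R_\alpha$. The normalized Gauss sum $G_K(\alpha)$ of this form is zero unless $\alpha\cdot Q$ vanishes on $R_\alpha$. In that case it has modulus $q^{-\rho/2}$.

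Consider the $\alpha$ of the latter kind with given $\rho$ and given $w=w(R_\alpha)$. On a smooth reduced piece of this set, the $R_\alpha$ form a subbundle. Differentiating $\alpha\cdot Q(x)=0$ for $x\in R_\alpha$ shows that every tangent vector $\gamma$ satisfies $\gamma\cdot Q|_{R_\alpha}=0$. So the set has dimension at most $w$, and $w\le(j+\rho)/\kappa$. Its contribution to $\sum|G_K(\alpha)|$ is $O(q^{(j+\rho)/\kappa-\rho/2})$.

Since $\#(Z\cap K)=q^{d-j-r}\sum_\alpha G_K(\alpha)$, we get
$$\#(Z\cap K)\ll q^{d-r-j(1-1/\kappa)} .\tag{4.3}$$
If $j=0$, then $\rho=0$ contributes only through $\alpha=0$. This proves the first assertion.

From now on $R_\alpha$ is the radical in the whole space. A non-smooth zero lies in $R_\alpha$ for some $\alpha\ne0$. Let $U_\alpha\ni\alpha$ be the space of those $\gamma$ whose polar form vanishes on $R_\alpha$. Differentiating as above shows that $O(q^w)$ parameters have $\dim U_\alpha=w$.

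On $R_\alpha$, each form in $U_\alpha$ is zero or, in characteristic $2$, the square of a linear form. Their common zeros thus form a subspace $K_\alpha\supset Z\cap R_\alpha$, of codimension at least $\kappa w$. By (4.3), these parameters account for $O(q^{d-r-(\kappa-2)w})$ zeros. Since $w\ge1$, the second assertion follows. ∎

**Proposition 4.2.2.** *For a $c$-stable system with $c>4$, there is a $q_0$ such that the system has a smooth zero over every $p$-adic field $E\supset k$ whose residue field has at least $q_0$ elements. Moreover, its locus of non-smooth zeros has dimension less than $d-r$.*

*Proof.* The function $\Phi$ of Lemma 2.2.5 has discrete values. Choose $(g,h)$ maximizing it, and let $\bar Q$ be the reduction of $h\cdot(Q\circ g)$.

Let $K$ be a subspace over the residue field. If we pass to the inverse image of $K$ in the lattice, we can divide $w(K)$ of the forms by a uniformizer. This changes $\Phi$ by $\frac c2w(K)-\operatorname{codim}K$. By maximality, $\bar Q$ satisfies the hypothesis of Lemma 4.2.1 with $\kappa=c/2$. For large $q$ it has a smooth zero, which lifts by Hensel's lemma.

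By (2.1) with $K=H$, the same hypothesis holds for $Q$ over $\mathbb C$. It therefore holds over the algebraic closure of the residue field at almost every prime. The second count in Lemma 4.2.1, over all finite extensions of such a residue field, gives the bound on the dimension. ∎

### 4.3. Real places

**Proposition 4.3.1.** *Under the hypotheses of Theorem 3.0.1, the system has a smooth zero at every real place.*

*Proof.* Triangulate the unit sphere $\mathbb S\subset T_{\mathbb R}^*$ semialgebraically, so that the rank and the signature of $B_\alpha$ are constant on each open simplex.

A tangent vector to the locus of rank $\rho$ vanishes on the radical of $B_\alpha$, which has codimension $\rho$. By (2.1), this locus is a cone of dimension at most $2\rho/c$. The balance hypothesis gives $i^+(B_\alpha)\ge2\rho/c$. Hence every simplex has dimension at most $i^+-1$.

We construct a continuous map $x:\mathbb S\to V_{\mathbb R}$ with
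$$\alpha(Q(x(\alpha)))>0\quad\text{for all }\alpha,$$
by induction on the skeleta. Such a map on the boundary of a simplex extends to a neighbourhood of the boundary, because the condition is open. Over the open simplex, the positive vectors form a fibre bundle whose fibre has the homotopy type of $S^{i^+-1}$. By the bound on the dimension, there is no obstruction to extending over the rest. After an approximation we may take $x$ polynomial.

Let $v\in V_{\mathbb R}$ be small, and consider the map $t\alpha\mapsto Q(v+tx(\alpha))$ on the unit ball. Its value at each boundary point $\alpha$ pairs positively with $\alpha$. By Brouwer's theorem it has a zero.

Thus, if $Z$ is the real zero set, the semialgebraic set $Z-\{tx(\alpha)\}$ contains a neighbourhood of $0$. Since $\{tx(\alpha)\}$ has dimension at most $r$, we get $\dim Z\ge d-r$. By Proposition 4.2.2, $Z$ contains a smooth zero. ∎

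**4.3.2.** *Proof of Theorem 3.0.1.* Choose an extension $k'/k$ of large odd degree in which every prime of norm less than $q_0$ is inert. By Propositions 4.2.2 and 4.3.1, the system has smooth zeros at all finite and real places of $k'$. In particular the variety of smooth zeros is nonempty, so it also has points at the complex places.

The Weil restriction from $k'$ to $\mathbb Q$ therefore has smooth zeros everywhere locally. Over $\mathbb C$ it is a direct sum of $c$-stable systems, so it satisfies (2.1) by 2.2.4. Proposition 4.1.2 applies. ∎

## 5. Monomial lattices

### 5.1. Definition

**5.1.1.** Write $\varphi=\langle a_1,\dots,a_N\rangle$, with orthogonal basis $e_1,\dots,e_N$. By resolution of singularities, choose a smooth projective model $X$ of $F/k$ and a simple normal crossings divisor $\bigcup\Delta_j$ with
$$\operatorname{div}a_i=\sum_j\nu_{ij}\Delta_j .$$
After blowing up strata, we may assume that every nonempty intersection $Y_\sigma=\bigcap_{j\in\sigma}\Delta_j$ is irreducible. These are the *strata*, and $Y_\emptyset=X$. Let $Y_\sigma^\circ$ be the complement in $Y_\sigma$ of the smaller strata. Let $z_j$ denote a local equation of $\Delta_j$.

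When $\sigma$ is fixed, we view $\nu_i$ in $\mathbb Z^\sigma$. For $w\in\mathbb Z^\sigma$ and $S\subset\mathbb Z^\sigma$, put
$$\mu(w)=\#\{i:\nu_i\equiv w\bmod2\},\qquad\mu(S)=\sum_{w\in S}\mu(w),$$
$$S*S=\{(w+w')/2:w,w'\in S,\ w\equiv w'\bmod2\}.$$
An *exponent set* is a subset of $\{w\in\mathbb N^\sigma:\mu(w)>0\}$ which is stable under adding $2\mathbb N^\sigma$.

**Definition 5.1.2.** A **monomial lattice** is a coherent subsheaf $\mathcal E\subset F^N$ of rank $N$ with the following property. For each stratum there is an exponent set $S_\sigma$ such that, near each point of $Y_\sigma^\circ$, the sheaf $\mathcal E$ is generated by the vectors
$$z^ue_i\qquad(2u+\nu_i\in S_\sigma).$$

Near such a point, $\mathcal T$ is generated by the $z^t$ with $t\in S_\sigma*S_\sigma$. One monomial lattice is $\bigoplus\mathcal O(\lfloor\frac12\operatorname{div}a_i\rfloor)e_i$.

**5.1.3.** We record two consequences of the definition.

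(a) Let $j\in\sigma$, and write $\bar w$ for $w$ with the $j$-th coordinate omitted. By localization, $S_\sigma$ projects into $S_{\sigma\setminus j}$. By finite generation, there is an $R\ge1$ with the following property: if $\mu(w)>0$, $w_j\ge R$ and $\bar w\in S_{\sigma\setminus j}$, then $w\in S_\sigma$.

(b) We may replace $S_\sigma$ by any cofinite exponent subset $S'$. For $\tau\supset\sigma$, we then replace $S_\tau$ by $\{w\in S_\tau:w|_\sigma\in S'\}$. The other sets do not change. The new lattice consists of the sections of $\mathcal E$ whose germ at the generic point of $Y_\sigma$ lies in the module defined by $S'$.

### 5.2. Local stability

**5.2.1.** Let $s=\dim Y_\sigma$ and $S=S_\sigma$. We say that $\mathcal E$ is *$c$-stable at $\sigma$* if every cofinite exponent subset $S'\subset S$ satisfies
$$c\,2^s\,\#(S*S\setminus S'*S')\le\mu(S\setminus S').\tag{5.1}$$

**Lemma 5.2.2.** *If $\mathcal E$ is $c$-stable at $\sigma$, then every finitely supported function $g:S\to\mathbb R_{\ge0}$ satisfies*
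$$\sum_{t\in S*S}\ \min_{w+w'=2t}\big(g(w)+g(w')\big)\le\frac2{c\,2^s}\sum_{w\in S}\mu(w)g(w).\tag{5.2}$$

*Proof.* We first show that (5.1) holds for all cofinite subsets $S'$. Fix $j\in\sigma$. The set $S$ is a union of half-lines in direction $j$, with step $2$. On each of them, replace the points missing from $S'$ by an initial segment of the same size. This compression preserves $\mu(S\setminus S')$.

If two subsets of $\mathbb N$ miss $p$ and $p'$ points, their sum misses at most $p+p'$ points. When the missing points are initial segments, the sum misses exactly the initial segment of length $p+p'$. Apply this to the pairs of half-lines of $S$ which contribute to a given half-line of $S*S$. It follows that compression does not decrease $\#(S*S\setminus S'*S')$. Repeated compression ends at an exponent set, which proves the claim.

Now take $S'=\{g\le x\}$. If the minimum in (5.2) exceeds $2x$, then $t\notin S'*S'$. Integrating (5.1) over $x\ge0$ gives (5.2). ∎

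**Proposition 5.2.3.** *For every $c<N/2^n$, there is a monomial lattice which is $c$-stable at all strata.*

*Proof.* Every monomial lattice is $(N/2^n)$-stable at $\emptyset$. We treat the strata by decreasing dimension, and we lower the constant by an arbitrarily small amount at each step.

Suppose that $\mathcal E$ is $c_1$-stable at $\sigma\setminus j$ for all $j\in\sigma$. Let $c_2<c_1$ be rational. We claim that
$$c_2\,2^s\,\#(S*S\setminus S'*S')-\mu(S\setminus S')\tag{5.3}$$
is bounded above on the cofinite exponent subsets $S'\subset S$. Granting this, choose $S'$ maximizing (5.3) and apply 5.1.3(b). The new lattice is $c_2$-stable at $\sigma$. It is unchanged at the other strata of dimension at least $s$.

To prove the claim, fix $\lambda\in\mathbb R_{>0}^\sigma$. For $j\in\sigma$ put
$$m_j(\bar w)=\max_{l\ne j}\lambda_lw_l/\lambda_j,\qquad\Omega_j=\{w\in S\setminus S':w_j\ge R+m_j(\bar w)/4\},$$
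where an empty maximum is $0$. Let $\bar w\in S_{\sigma\setminus j}$, and let $i$ satisfy $\bar\nu_i\equiv\bar w\bmod 2$. Let $g_i(\bar w)$ be the number of $w\in\Omega_j$ above $\bar w$ with $w\equiv\nu_i\bmod2$. Let $g(\bar w)$ be the mean of $g_i(\bar w)$ over these $i$. Then $\sum\mu(\bar w)g(\bar w)=\mu(\Omega_j)$.

By 5.1.3(a), $S'$ contains a point $w\equiv\nu_i$ above $\bar w$ with
$$w_j\le R+m_j(\bar w)/4+2+2g_i(\bar w).$$
Suppose that $\bar w+\bar w'=2\bar t$. Then $m_j(\bar w)$ and $m_j(\bar w')$ are at most $2m_j(\bar t)$. Also $S'*S'$ is stable under adding $\mathbb N^\sigma$. So among the points $t$ above $\bar t$ with
$$t_j\ge R+2+m_j(\bar t)/2,\tag{5.4}$$
at most $g_i(\bar w)+g_i(\bar w')$ lie outside $S'*S'$. Average over $i$, and apply (5.2) at $\sigma\setminus j$, where the dimension is $s+1$. We find that at most $\mu(\Omega_j)/(c_12^s)$ points of $S*S\setminus S'*S'$ satisfy (5.4).

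All but finitely many $t\in\mathbb N^\sigma$ satisfy (5.4) for an index $j$ maximizing $\lambda_jt_j$. Therefore
$$c_12^s\,\#(S*S\setminus S'*S')\le\sum_j\mu(\Omega_j)+O_\lambda(1),$$
uniformly in $S'$.

Number the elements of $\sigma$ by $1,\dots,|\sigma|$, and average over the choices $\lambda_l=17^{lp}$ for $p=1,\dots,K$. If $w\in\Omega_j\cap\Omega_l$ with $j\neq l$, then $\lambda_jw_j/\lambda_lw_l\in[1/4,4]$. For given $w,j,l$, this happens for at most one $p$. So the mean of $\sum_j\mu(\Omega_j)$ is at most $(1+|\sigma|^3/K)\,\mu(S\setminus S')$. For large $K$ this bounds (5.3). ∎

### 5.3. From local to global stability

**Lemma 5.3.1.** *Let $Y$ be a smooth polarized projective complex scheme of pure dimension $s$, and let $A,A'$ be line bundles on $Y$. Consider filtrations compatible with the multiplication of sections. Then, uniformly in the filtrations as $D\to\infty$,*
$$\deg H^0(A\otimes A'(2D))\le(2^s+o(1))\big(\deg H^0(A(D))+\deg H^0(A'(D))\big).$$

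*Proof.* Choose hermitian metrics, with positive curvature on $\mathcal O(1)$, and use the associated $L^2$ norms. Let $K^A_D$ be the Bergman kernel of $A(D)$. We use the leading term of its expansion [MM, §§4.1–4.2]. In normal coordinates centred at $x$, and in the radially parallel trivialization,
$$K^A_D(x,y)=D^s\Big(e^{-\pi D|y|^2/2}+O\big(D^{-1/2}(1+\sqrt D|y|)^{-2s-1}\big)\Big).$$
Away from the diagonal the kernel is $O(D^{-\infty})$.

Let $\mathsf m$ be the multiplication map. The operator $\mathsf m\mathsf m^*$ has kernel $K_D^AK_D^{A'}$. Comparing it with $K_{2D}^{A\otimes A'}$ by Schur's test gives
$$\mathsf m\mathsf m^*=(D/2)^s(1+o(1))$$
in operator norm.

Choose orthonormal bases $(x_i)$, $(x'_j)$, $(y_l)$ adapted to the three filtrations, with weights $b_i$, $b'_j$, $b''_l$. If the matrix coefficient $\mathsf m_{ij}^l$ is nonzero, then $b''_l\le b_i+b'_j$. Moreover
$$\sum_{i,j}|\mathsf m_{ij}^l|^2=(D/2)^s(1+o(1)),\qquad\sum_{j,l}|\mathsf m_{ij}^l|^2=\int_Y|x_i|^2K_D^{A'}(x,x)=D^s(1+o(1)),$$
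and likewise with $i$ and $j$ exchanged. Sum the inequalities $b''_l\le b_i+b'_j$ with the weights $|\mathsf m_{ij}^l|^2$. ∎

**Proposition 5.3.2.** *Suppose that $\mathcal E$ is $c_1$-stable at all strata, and let $c<c_1$. Then (3.1) is $c$-stable for all large $D$.*

*Proof.* We work over $\mathbb C$. Only finitely many coherent sheaves will occur, so we may assume that their twists have no higher cohomology.

Let $\mathcal J_s$ be the ideal of the union of the strata of dimension at most $s$. Thus $\mathcal J_{-1}=\mathcal O_X$ and $\mathcal J_n=0$. Inside the spaces $V$ and $T$ of (3.1), put
$$V_s^M=H^0(\mathcal J_s^M\mathcal E(D)),\qquad T_s^M=H^0(\mathcal J_s^M\mathcal T(2D)).$$
We prove the following statement by induction on $s$.

> $(\mathrm H_s)$ For all $c<c_1$ and $M\ge1$, there is an $M'$ such that $c\deg(T/T_s^M)\le2\deg(V/V_s^{M'})$ for all large $D$ and all compatible filtrations.

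The case $s=-1$ is trivial, and the case $s=n$ is the proposition. Fix $s\ge0$, $M$, and $c<c_2<c_1$. Put $\bar{\mathcal E}=\mathcal E/\mathcal J_s^M\mathcal E$ and $\bar{\mathcal T}=\mathcal T/\mathcal J_s^M\mathcal T$. The quotient filtrations on their spaces of sections $\bar V$ and $\bar T$ are compatible.

*Step 1.* We show that for each $m$ there is an $m'$ such that, for large $D$,
$$c_2\deg\operatorname{im}(T_{s-1}^{m'}\to\bar T)\le2\deg\operatorname{im}(V_{s-1}^m\to\bar V).\tag{5.5}$$

Let $Y_\sigma$ be a stratum of dimension $s$, and put $\Theta=\sum_{j\notin\sigma}\Delta_j$. This divisor contains every other stratum of dimension at most $s$. Consider the finitely many $w=2u+\nu_i\in S_\sigma$ and $t\in S_\sigma*S_\sigma$ whose monomials are nonzero in $\bar{\mathcal E}$, respectively $\bar{\mathcal T}$, along $Y_\sigma^\circ$. For a large integer $p$, put
$$A_{i,w}=\mathcal O\Big(-\sum_{j\in\sigma}u_j\Delta_j-p\Theta\Big)e_i,\qquad A'_{i,w}=A_{i,w}\Big(\sum_{j\notin\sigma}\nu_{ij}\Delta_j\Big),$$
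$$C_t=\mathcal O\Big(-\sum_{j\in\sigma}t_j\Delta_j-2p\Theta\Big).$$
The first two lie in $\mathcal J_{s-1}^m\mathcal E$, the third lies in $\mathcal T$, and
$$B(A_{i,w},A'_{i,w'})=C_{(w+w')/2}.$$

By the Artin–Rees lemma, for large $p$ the subsheaves of $\bar{\mathcal E}$ and $\bar{\mathcal T}$ generated by these line bundles have no nonzero section supported on $\Theta$. They are thus supported on $Y_\sigma$, and their sections are determined on $Y^\circ_\sigma$. Summing over $\sigma$, we get subsheaves $\mathcal A,\mathcal A'\subset\bar{\mathcal E}$ and $\mathcal C\subset\bar{\mathcal T}$. The quotient $\bar{\mathcal T}/\mathcal C$ is supported on the smaller strata. Hence $\mathcal C\supset\mathcal J_{s-1}^{m'}\bar{\mathcal T}$ for some $m'$.

Filter these three sheaves first by an ordering of the strata, and then by leading exponent, for the graded lexicographic order on $\mathbb Z^\sigma$. In $\mathcal A$, break ties by increasing $i$. In $\mathcal A'$, break them by decreasing $i$. The graded pieces are the restrictions to $Y_\sigma$ of $A_{i,w}$, $A'_{i,w}$ and $C_t$.

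Sections belonging to different strata pair to zero. Since ties are broken in opposite orders, $B$ induces on the graded pieces the isomorphisms
$$A_{i,w}|_{Y_\sigma}\otimes A'_{i,w'}|_{Y_\sigma}\to C_t|_{Y_\sigma}\qquad(w+w'=2t).$$
If $t$ is on our list, then so are all such $w$ and $w'$.

Let $\delta_{i,w}$, $\delta'_{i,w}$ and $\delta''_t$ be the degrees of the corresponding subquotients of $\bar V$ and $\bar T$. Lemma 5.3.1 gives
$$\delta''_t\le(2^s+o(1))(\delta_{i,w}+\delta'_{i,w'}).$$
Average over $i$ and over the exchange of $w$ and $w'$. Then apply (5.2) to
$$g(w)=\frac1{2\mu(w)}\sum_i(\delta_{i,w}+\delta'_{i,w}),$$
extended by zero. Summing over $\sigma$, we obtain
$$c_1\deg H^0(\mathcal C(2D))\le(1+o(1))\big(\deg H^0(\mathcal A(D))+\deg H^0(\mathcal A'(D))\big).$$
This implies (5.5).

*Step 2.* Given $m$, choose $m'$ as in Step 1. By $(\mathrm H_{s-1})$ there is an $m^+>m$ with $c_2\deg(T/T_{s-1}^{m'})\le2\deg(V/V_{s-1}^{m^+})$. Add this to (5.5). For $M'\ge\max(M,m^+)$ we have $V_s^{M'}\subset V_{s-1}^{m^+}$, and so
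$$\begin{aligned}c_2\deg\bar T&\le2\deg(V_{s-1}^m/V_s^{M'})+2\deg(V/V_{s-1}^{m^+})\\&=2\deg(V/V_s^{M'})+2\deg(V_{s-1}^m/V_{s-1}^{m^+}).\end{aligned}$$
Apply this to $m_1,\dots,m_K$, where $m_{l+1}=m_l^+$ and $M'\ge\max(M,m_{K+1})$. The $K$ last terms add up to at most $2\deg(V/V_s^{M'})$. Averaging gives
$$c_2\deg\bar T\le2(1+1/K)\deg(V/V_s^{M'}).$$
For large $K$ this is $(\mathrm H_s)$. ∎

## 6. The signature on sections

In this section $\varphi$ is torsion, and $\mathcal E$ is any monomial lattice.

### 6.1. Division by a general linear form

The following lemma is a weak form of Green's hyperplane restriction theorem [Gr], adapted to powers.

**Lemma 6.1.1.** *Let $M$ be a finitely generated graded module over $P=\mathbb R[x_0,\dots,x_q]$, and fix $e$. For large $D$, every subspace $K\subset M_D$ of codimension $\rho$ satisfies*
$$\operatorname{codim}(K+H^eM_{D-e})\le C\rho/D$$
*for a general linear form $H$. The constant $C$ depends only on $M$ and $e$.*

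*Proof.* Present $M$ as a quotient of a free module, and filter by the summands. This reduces us to $M=P$, and we may assume $q\ge1$.

In general coordinates the initial space of $K$ is Borel-fixed [Ei, Theorem 15.20]. So the set of the $\rho$ monomials outside it is stable under replacing a variable by $x_q$. Let $\rho_j$ of these monomials have $x_q$-exponent $j$.

Deleting a random factor from a uniformly distributed monomial of given degree gives a uniformly distributed monomial. Hence $\rho_j/\binom{D-j+q-1}{q-1}$ is nondecreasing in $j$. For $j\le D/2$, the denominators agree up to a factor $2^q$. It follows that $\rho_j=O(\rho/D)$ for $j<e$. Take $H=x_q$. ∎

### 6.2. Local symmetries

**6.2.1.** Let $\xi\in Y_\sigma^\circ$ be any point. Near $\xi$, after rescaling the $e_i$ by monomials, we can write
$$\varphi=\mathop{\perp}_{\varepsilon\in\{0,1\}^\sigma}z^\varepsilon\varphi_\varepsilon,\qquad\mathcal E=\bigoplus_\varepsilon\mathfrak b_\varepsilon^{\oplus\mu(\varepsilon)}.$$
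Here $\varphi_\varepsilon$ is diagonal with unit entries, and $\mathfrak b_\varepsilon$ is an ideal. In particular, every regular matrix which respects the blocks defines an endomorphism of $\mathcal E$, and so does its adjoint.

Every ordering of $k(\xi)$ lifts to orderings of $F$ with arbitrary signs on the $z_j$. Since $\varphi$ has signature zero at all of them, each $\varphi_\varepsilon$ has signature zero on $\operatorname{Sper}k(\xi)$. By Pfister's principle, $m\times\varphi_\varepsilon\simeq-(m\times\varphi_\varepsilon)$ over $k(\xi)$ for some $m\ge1$.

Noetherian induction now gives an integer $m$ and homogeneous polynomials $h_1,\dots,h_l$ without common zero on $X$, with two properties:

- a decomposition as above holds on the affine open set $X_{h_\nu}$;
- these isometries exist over the reduced locus $h_1=\dots=h_{\nu-1}=0$ in $X_{h_\nu}$.

Isometries lift through nilpotent ideals. We then lift their matrices to $X_{h_\nu}$ and clear denominators. Let $\mathcal R$ be the graded ring of the maps $\mathcal E^{\oplus m}\to\mathcal E^{\oplus m}(e)$ which have an adjoint. We conclude that, for any $k_1,\dots,k_{\nu-1}\ge1$, there are $b_\nu\ge1$ and homogeneous $J_\nu,g_{\nu i}\in\mathcal R$ with
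$$J_\nu^*J_\nu=-h_\nu^{2b_\nu}+\sum_{i<\nu}g_{\nu i}h_i^{k_i}.\tag{6.1}$$

**Proposition 6.2.2.** *For every $\epsilon>0$, the system (3.1) is $\epsilon$-balanced for all large $D$.*

*Proof.* Fix a real place. Put $M=\bigoplus_{D\ge0}H^0(X_{\mathbb R},\mathcal E(D))^{\oplus m}$. Let $B_\alpha$ have rank $\rho$, and let $\mathcal H$ be the quotient of $M_D$ by the radical of $m\times B_\alpha$. It carries a nondegenerate form $\langle\,,\rangle$, of dimension $m\rho$ and signature $m\operatorname{sign}B_\alpha$.

All elements of $\mathcal R_{\mathbb R}$ used below have degree bounded in terms of $\epsilon$, independently of $D$ and $\alpha$. By Lemma 6.1.1, we choose $H$ so that $H^eM_{D-e}$ has image of codimension $O_\epsilon(\rho/D)$ in $\mathcal H$ for all these degrees $e$.

*Step 1: an approximate action.* Let $f\in\mathcal R_{\mathbb R}$ have degree $e$. The formula
$$(H^ey,H^ey')\mapsto\langle fy,H^ey'\rangle=\langle H^ey,f^*y'\rangle$$
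defines a bilinear form on the image of $H^eM_{D-e}$. Extend it to $\mathcal H$, and write it as $\langle[f]\,\cdot,\cdot\rangle$ with $[f]\in\operatorname{End}\mathcal H$. If $f=f^*$, we take $[f]$ self-adjoint.

The vector $[f]H^ey-fy$ is orthogonal to $H^eM_{D-e}$, so it lies in a space of dimension $O_\epsilon(\rho/D)$. Consequently, modulo operators of rank $O_\epsilon(\rho/D)$, the assignment $f\mapsto[f]$ respects sums, products and adjoints, and it sends the powers of $H$ to $1$.

*Step 2: approximate projections.* We choose $k_1,\dots,k_l$ successively. Once the earlier ones are known, (6.1) provides $J_\nu$ and $b_\nu$. Among the numbers $2^ib_\nu$ with $1\le i\le m/\epsilon+1$, there is a $k_\nu$ with
$$\operatorname{rk}[h_\nu]^{k_\nu}-\operatorname{rk}[h_\nu]^{2k_\nu}\le\epsilon\rho .$$
Only finitely many sequences $(k_\nu)$ can arise, which justifies the bound on the degrees.

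The image and the kernel of $[h_\nu]^{k_\nu}$ are each other's orthogonal. They meet in dimension at most $\epsilon\rho$. Let $p_\nu$ be the orthogonal projection onto a complement of this intersection in the image.

Take $D$ large. We write $\approx$ for equality of operators up to rank $O(\epsilon\rho)$, and for equality of numbers up to $O(\epsilon\rho)$. The constants depend only on $l$ and $m$.

Every $[f]$ commutes with $[h_\nu]^{k_\nu}$ up to rank $O_\epsilon(\rho/D)$. It therefore nearly preserves the image and the kernel, so $[f]p_\nu\approx p_\nu[f]$. The same argument gives $p_ip_\nu\approx p_\nu p_i$. Choose self-adjoint operators
$$\pi_\nu\approx p_\nu\prod_{i<\nu}(1-p_i).$$
Up to $\approx$, these are pairwise orthogonal idempotents.

A bounded power of $H$ lies in the ideal $(h_1^{k_1},\dots,h_l^{k_l})$ on $X$. Hence $\prod_\nu(1-p_\nu)\approx0$, and so $\sum\pi_\nu\approx1$. Let $\beta_\nu$ be the form $\langle\pi_\nu\cdot,\cdot\rangle$. Then $\sum\operatorname{rk}\beta_\nu\approx m\rho$. Since both indices of inertia are subadditive, it follows that
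$$m\operatorname{sign}B_\alpha\approx\sum_\nu\operatorname{sign}\beta_\nu .$$

*Step 3.* For $i<\nu$ we have $[h_i]^{k_i}\pi_\nu\approx0$. So (6.1) gives
$$[J_\nu]^*\pi_\nu[J_\nu]\approx-[h_\nu]^{b_\nu}\pi_\nu[h_\nu]^{b_\nu}.$$
Since $2b_\nu\le k_\nu$, both sides have rank $\approx\operatorname{rk}\beta_\nu$. A pullback of $\beta_\nu$ has indices at most those of $\beta_\nu$. If it has nearly the same rank, it thus has nearly the same signature.

The left side is such a pullback, and the right side is the negative of one. Therefore $\operatorname{sign}\beta_\nu\approx-\operatorname{sign}\beta_\nu$. We conclude that $\operatorname{sign}B_\alpha=O(\epsilon\rho)$, and $\epsilon$ was arbitrary. ∎

This completes the proof of Theorem 3.0.2.

## 7. Applications

### 7.1. The $u$-invariant

**7.1.1.** *Proof of Theorem 3.0.3.* Let $\varphi$ be a torsion form of dimension $N>2^{n+2}$. Choose a rational number $c$ with $4<c<N/2^n$. By Theorem 3.0.2, some system (3.1) is $c$-stable and $(1-4/c)$-balanced. By Theorem 3.0.1, it has a nonzero zero over an extension $k'/k$ of odd degree.

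Since $k$ is algebraically closed in $F$, the ring $F\otimes_kk'$ is a field of odd degree over $F$. The form $\varphi$ is isotropic over it. By Springer's theorem, $\varphi$ is isotropic over $F$. Thus $u(F)\le2^{n+2}$.

The reverse inequality is classical. Let $x$ be a closed point of a smooth model, with regular parameters $t_1,\dots,t_n$. By weak approximation, there is a quaternion division algebra $(\bar a,\bar b)$ over the number field $k(x)$ with $\bar a$ totally positive. Lift $\bar a$ to a sum of squares $a$ in the local ring, and lift $\bar b$ to $b$. The form
$$\langle1,-a\rangle\otimes\langle1,-b\rangle\otimes\langle1,t_1\rangle\otimes\dots\otimes\langle1,t_n\rangle$$
has dimension $2^{n+2}$. It is torsion because $a$ is a sum of squares. It is anisotropic by Springer's theorem for valued fields, applied $n$ times. ∎

### 7.2. Arithmetic schemes

The theorem measures, term by term, what is lost in passing from the Gersten–Witt complex to the Gersten complex on the real scheme of [JX].

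**Corollary 7.2.1.** *Let $X$ be a scheme of finite type over $\mathbb Z[1/2]$. Let $x\in X$ have closure of dimension $\delta$, and let $L$ be a one-dimensional $k(x)$-vector space. The largest dimension of an anisotropic form in the kernel of*
$$\operatorname{Sign}:\mathrm W(k(x),L)\to C(x_r,\mathbb Z(L))$$
*is $2^{\delta+1}$.*

*Proof.* Trivialize $L$. In characteristic zero, $k(x)$ has transcendence degree $\delta-1$, and Theorem 3.0.3 applies. In positive characteristic it has transcendence degree $\delta$. The upper bound is then (U1). The lower bound follows as in 7.1.1, from an anisotropic binary form over a finite field. ∎

**Corollary 7.2.2.** *Let $F$ be as in Theorem 3.0.3. Suppose that two forms $\varphi,\psi$ over $F$ have the same dimension and the same signature at every ordering. Then*
$$\varphi\simeq\theta\perp\varphi',\qquad\psi\simeq\theta\perp\psi',\qquad\dim\varphi'=\dim\psi'\le2^{n+1}.$$
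*The bound is optimal.*

*Proof.* The largest dimension of a common subform is the Witt index of the torsion form $\varphi\perp-\psi$. This gives the bound. For optimality, write the form of 7.1.1 as $\varphi\perp-\psi$ with $\dim\varphi=\dim\psi$. ∎

**Remark 7.2.3.** The torsion hypothesis is used only in 6.2.1. We do not prove a local-global principle for forms of nonzero signature, and the argument gives no explicit bound on the height of an isotropic vector.
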